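\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Pf}{{\em Proof}. }
\newcommand{\EPf}{\hbox{}\hfill$\Box$\vspace{.5cm}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PU}{\mathbf{PU}}
\newcommand{\SU}{\mathbf{SU}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\Un}{\mathbf{U}}
\newcommand{\inte}{\operatorname{int}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\title{Stable existence of spherical CR structures on closed 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every closed oriented three manifold admits a spherical CR structure after connected sum with sufficiently many copies of $S^2\times S^1$. More precisely, spherical CR structures satisfy an existence h-principle up to this stabilization. We determine which representations into $\PU(2,1)$ and which contact structures are stably realized, and we show that every compact spherical CR three manifold with boundary embeds in a closed one. In particular there exist overtwisted closed spherical CR manifolds, which disproves the conjecture that they are always tight. The h-principle also holds for flat conformal structures.
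\end{abstract}

\section{Introduction}

Cartan showed in \cite{C} that a CR structure on a three manifold has null curvature exactly when it is locally equivalent to the sphere $S^3\subset\C^2$. Such a structure is called spherical. It is given by an atlas with values in $S^3$ and transition maps in $\PU(2,1)$. Falbel and Veloso \cite{FV} placed CR structures in the larger class of flag structures. They observed that every orientable three manifold carries a flag structure of null curvature, by the h-principle for totally real immersions, and they recalled that the corresponding existence problem for spherical CR structures is open.

The known closed examples come from special constructions. They include many Seifert manifolds (see \cite{BS,FG}), Dehn fillings of certain cusped hyperbolic manifolds (see \cite{S,DF,A,MX} and their references) and connected sums of these. In the other direction, Goldman \cite{G1} proved that the three torus and the torus bundles with Sol geometry have no spherical CR structure. Open orientable three manifolds always have one \cite{J}, and it may be overtwisted. Closed ones were expected to be much more rigid: Cheng \cite{Ch} states the conjecture that the contact structure of a closed spherical CR three manifold is tight.

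In this work we solve the existence problem up to stabilization. Write
$$
M_k=M\,\#\,k(S^2\times S^1)
$$
for the connected sum of $M$ with $k$ copies of $S^2\times S^1$. We prove that {\sl for every closed connected oriented three manifold $M$ and every sufficiently large $k$, the manifold $M_k$ has a spherical CR structure} (Theorem \ref{theorem:existence}). One may prescribe the holonomy on $\pi_1(M)$, subject only to a parity condition which is also necessary (Theorem \ref{theorem:holonomy}). {\sl Every compact spherical CR three manifold with boundary embeds in a closed one} (Theorem \ref{theorem:embedding}). {\sl The tightness conjecture is false}, already for connected sums of copies of $S^2\times S^1$, and some closed spherical CR manifolds carry no tight contact structure at all (Theorem \ref{theorem:overtwisted}). We also determine which contact structures become spherical after stabilization (Theorem \ref{theorem:contact}).

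The closest earlier results concern flat conformal structures. Hwang \cite{Hw}, for closed orientable three manifolds $M$, and Kapovich \cite{K}, for closed spin four manifolds, proved that $M\# N$ is conformally flat for some closed manifold $N$ depending on $M$. Luo \cite{L} constructed flat conformal structures with cone singularities on all closed orientable three manifolds. Our proof covers the conformal case as well, and shows that in dimension three one can take $N$ to be a connected sum of copies of $S^2\times S^1$. The statement on holonomy is a stable analogue of the theorem of Gallo, Kapovich and Marden \cite{GKM} for projective structures on surfaces.

We now describe the contents of the sections. All the results follow from one filling theorem (Theorem \ref{theorem:filling}): every immersed two sphere in $S^3$ bounds, on either side, a spherical CR manifold diffeomorphic to a connected sum of a ball and copies of $S^2\times S^1$.

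In section \ref{section:definition} we give the definitions and recall the circle bundles associated to Fuchsian groups. We also introduce structures with branching of order three along chains. Branched CR structures appear in \cite{FW,Cas}.

In section \ref{section:necklaces} we replace branching along an arbitrary unknot by branching along a necklace of small chains. This is done with a covering of degree five whose total space has free fundamental group (Proposition \ref{proposition:covering}). The necklaces are those of Antoine, which were used for group actions on $S^3$ in \cite{FS} (see also \cite{BC}).

In section \ref{section:branched} we fill every immersed sphere by a branched structure. We decompose a regular homotopy into local moves, following the idea of the wrinkles of Eliashberg and Mishachev \cite{EM1}, and we realize each move inside one of the coverings of section \ref{section:necklaces}.

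Section \ref{section:removing} contains the main idea. We replace all the branch curves by a single circle bundle over a surface with boundary, and we recover control of the topology by a Dehn filling which kills the fiber. The Dehn filling needs branch curves of its own. They do not depend on the surface, so they can be absorbed by the same circle bundle.

In section \ref{section:hprinciple} we prove the h-principle (Theorem \ref{theorem:hprinciple}) and its first consequences, and in the last section we treat contact structures. We do not estimate $k$ and we do not claim that the structures are uniformizable. The question of which prime manifolds carry a spherical CR structure is not decided here.

\section{Spherical structures in dimension 3}\label{section:definition}

Let $S^3=\{(z,w)\in\C^2 : |z|^2+|w|^2=1\}$. In the whole paper $G$ is either $\PU(2,1)$ (the CR case) or the group $\SO_0(4,1)$ of orientation preserving M\"obius transformations (the conformal case).

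\begin{dfn}
A spherical structure on an oriented three manifold, possibly with boundary, is a maximal atlas of orientation preserving embeddings of open subsets into $S^3$ whose transition maps are locally restrictions of elements of $G$.
\end{dfn}

Suppose that two boundary components of such manifolds are identified, and that near each point there are charts on the two sides which agree on the common surface and have their images on opposite sides of it. These pairs of charts define a spherical structure on the glued manifold.

For instance, let $B_1$ and $B_2$ be disjoint closed balls, each identified with its image in a chart. A high power $g$ of a suitable loxodromic element sends $S^3\setminus \inte B_1$ into $\inte B_2$. Remove $\inte B_1$ and $g(S^3\setminus B_1)\subset B_2$, and glue by $g$. This is the usual connected sum of spherical structures (see \cite{BS}). If the two balls lie in the same connected manifold, it adds a summand $S^2\times S^1$.

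\subsection{Circles and circle bundles}\label{subsection:bundles}

Let $\Lambda=\{w=0\}\subset S^3$. A {\sl circle} is the image of $\Lambda$ by an element of $G$. Circles are chains in the CR case and round circles in the conformal case. For $0<r<1$ the set
$$
T_r=\{(z,w)\in S^3 : |z|\geq r\}
$$
is a tubular neighborhood of $\Lambda$. On $\partial T_r$ let $h$ be a curve with $z$ constant, oriented by $\arg w$, and $\sigma$ a curve with $w$ constant, oriented by $\arg z$. They are the meridian and the Seifert longitude of $\Lambda$.

The projection $(z,w)\mapsto z$ makes $S^3\setminus\Lambda$ a principal circle bundle over the open unit disc, with fiber $h$. In the CR case $\SU(1,1)\subset G$ acts on it by
$$
(z,w)\mapsto\left(\frac{az+b}{\bar bz+\bar a},\ \frac{w}{\bar bz+\bar a}\right).
$$
In the conformal case $\SO_0(2,1)\subset G$ acts projectively on $z$ and multiplies $w$ by a positive function of $z$. In both cases the action is by automorphisms of the principal bundle. It covers the group of orientation preserving isometries of the hyperbolic plane, in the Poincar\'e model and in the Klein model respectively. The sets $\{|z|\leq r\}$ are hyperbolic discs.

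Let $\Sigma$ be a closed oriented hyperbolic surface of genus $g$. In the CR case we lift its Fuchsian group to $\SU(1,1)$. The quotient of $S^3\setminus\Lambda$ is a circle bundle
$$
C_\Sigma\rightarrow\Sigma
$$
with a spherical structure. In the CR case its Euler number is $\pm(g-1)$, because $(\bar bz+\bar a)^{-2}$ is the derivative of the action on the disc. In the conformal case the Euler number is zero. In both cases it is divisible by three if $g\equiv1 \pmod 3$.

\subsection{Free manifolds}

We say that a compact connected oriented three manifold is {\sl free} if all its boundary components are spheres and its fundamental group is free, possibly trivial. By the prime decomposition and the Poincar\'e conjecture, a free manifold is the complement of finitely many open balls in $S^3\#\,k(S^2\times S^1)$ for some $k\geq0$ (see \cite[Chapter 5]{He} and \cite{MT}).

We will use repeatedly the following consequence of van Kampen's theorem. If a compact connected oriented three manifold is cut along disjoint spheres, then it is free if and only if all the pieces are free. Capping boundary spheres with balls does not affect the condition.

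\subsection{Branched structures}

A {\sl triple torus} is a boundary component of a manifold with a spherical structure, together with a covering of degree three from a collar of this component onto a set
$$
\{(z,w)\in S^3 : r-\eta<|z|\leq r\},\qquad 0<\eta<r<1,
$$
which is locally a chart and for which the preimage of $h$ is connected. We call this preimage the {\sl fiber} and $r$ the {\sl radius} of the torus. The covering is determined by a homomorphism $H_1(\partial T_r)\rightarrow\Z/3$ sending $h$ to $1$. The image of $\sigma$ is called the {\sl twist}.

\begin{dfn}\label{definition:branched}
A branched structure on a compact oriented three manifold $W$ consists of finitely many disjoint solid tori $U_i\subset\inte W$, called tubes, and a spherical structure on $W^\circ=W\setminus\bigcup\inte U_i$, such that:\newline
1. Each $\partial U_i$ is a triple torus of $W^\circ$ whose fiber is a meridian of $U_i$.\newline
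2. The sum of the twists of the tori $\partial U_i$ is zero in $\Z/3$.
\end{dfn}

The model for a tube is a triple covering of $T_r$ branched along $\Lambda$.

\begin{dfn}
Let $S$ be an oriented two sphere and $f:S\rightarrow S^3$ an immersion. A filling of $f$ is a free manifold with oriented boundary $S$ and a spherical structure whose developing map near $S$ can be chosen to restrict to $f$. A branched filling is defined in the same way with a branched structure.
\end{dfn}

\section{Necklaces of circles and a covering of degree five}\label{section:necklaces}

\subsection{Necklaces}

Consider the solid torus $V=(\R/\Z)\times[-1,1]^2$ with coordinates $(u,v,s)$. Let $\mu$ be its meridian and $\lambda$ the longitude $\{v=0,\ s=1\}$.

Let $m\geq4$ be even. In the annulus $\{s=0\}$ draw the $m$ Euclidean circles with centers $(n/m,0)$, $n\in\Z/m$, and radius $2/(3m)$. Consecutive ones cross at two points and there are no other crossings. Resolve the crossings in the direction of $s$, so that each of two consecutive curves passes once over the other, and so that the result is invariant under the translation $u\mapsto u+2/m$. A {\sl necklace of length $m$} is a link $L=c_1\cup\dots\cup c_m$ which is isotopic in $\inte V$ to a link obtained in this way.

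\begin{lem}\label{lemma:necklace}
Let $K_0$ be a knot in an open set $O\subset S^3$. There exist an embedding $V\subset O$ and a necklace $L\subset V$ such that:\newline
1. The core of $V$ is isotopic to $K_0$ in $O$, and its linking number with $\lambda$ is divisible by $3$.\newline
2. The length of $L$ is divisible by $12$, and every component of $L$ is a circle of $S^3$.
\end{lem}

\Pf We start with the CR case. Isotope $K_0$ in $O$ to a Legendrian knot $K$. After at most two stabilizations its Thurston--Bennequin number is divisible by $3$ (see \cite{Ge} for these operations).

On the complement of a point outside $K$ we use Heisenberg coordinates $(\zeta,t)\in\C\times\R$ (see \cite{G2}). The group law and the contact form are
$$
(\zeta,t)(\zeta',t')=\bigl(\zeta+\zeta',\ t+t'+2\Im(\zeta\bar\zeta')\bigr),\qquad dt-2\Im(\zeta\,d\bar\zeta).
$$
Left translations belong to $G$, and the curves $\{|\zeta|=\eps,\ t=0\}$ are chains. Write $K(u)=(\kappa(u),t(u))$ with $u\in\R/\ell\Z$, $|\kappa'|=1$ and $t'=2\Im(\kappa\bar\kappa')$. For small $\delta$ the map
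$$
(u,v,s)\mapsto\bigl(\kappa(u)+iv\kappa'(u),\ t(u)+s\bigr),\qquad |v|,|s|\leq\delta,
$$
is an embedding into $O$. Up to rescaling the three coordinates, this is our embedding of $V$. The curve $\lambda$ is a translate of $K$ transverse to the contact planes, so its linking number with $K$ is the Thurston--Bennequin number.

Let $m$ be a large multiple of $12$. Put $\eps=2\ell/(3m)$, $u_n=n\ell/m$ and $K(u_n)=(\kappa_n,t_n)$. The curve
$$
c_n=\bigl\{\bigl(\zeta,\ t_n+2\Im(\kappa_n\bar\zeta)\bigr) : |\zeta-\kappa_n|=\eps\bigr\}
$$
is a left translate of $\{|\zeta|=\eps,\ t=0\}$, so it is a chain. It lies at distance $O(\eps)$ from $K(u_n)$, hence in $V$. In the coordinates $((u-u_n)/\eps,v/\eps)$ the projections of $c_n$ and $c_{n+1}$ converge in the $C^1$ topology, uniformly in $n$, to the unit circles with centers $(0,0)$ and $(3/2,0)$. Therefore, for large $m$, the projection of $L=\bigcup c_n$ to the annulus is isotopic to that of a necklace.

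It remains to check the crossings. As $K$ is Legendrian,
$$
t_{n+1}-t_n=2\Im\bigl(\kappa_n\,\overline{(\kappa_{n+1}-\kappa_n)}\bigr)+O(\eps^3).
$$
At a crossing with first coordinate $\zeta$, the height of $c_{n+1}$ above $c_n$ is then
$$
2\Im\bigl((\kappa_{n+1}-\kappa_n)\,\overline{(\zeta-\kappa_n)}\bigr)+O(\eps^3)=\mp\frac{3\sqrt7}{4}\,\eps^2+O(\eps^3),
$$
where the sign is opposite to that of $v$. So $L$ is a necklace.

In the conformal case let $K(u)$ be an arc length parametrization of $K_0$ in a stereographic chart $\R^3$. Choose an orthonormal normal frame $(\nu_1,\nu_2)$ giving the Seifert framing, and embed $V$ by $K(u)+v\nu_1(u)+s\nu_2(u)$. With $\eps$ and $u_n$ as before, let $c_n$ be the round circle with center $K(u_n)$ and radius $\eps$ in the plane spanned by $K'(u_n)$ and $\nu_1(u_n)+(-1)^n\nu_2(u_n)$. In the coordinates $(u-u_n,v,s)/\eps$, the curves $c_n$ and $c_{n+1}$ converge to the unit circles with centers $(0,0,0)$ and $(3/2,0,0)$ in the planes $s=(-1)^nv$ and $s=-(-1)^nv$. Their projections cross transversally twice, once with $v>0$ and once with $v<0$. The curve on top depends only on the sign of $(-1)^nv$. So $L$ is again a necklace.
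\EPf

\subsection{The covering}

\begin{prop}\label{proposition:covering}
Let $K_0$ be an unknot of $S^3$ contained in an open set $O$. There exist a solid torus $V\subset O$, with core isotopic to $K_0$ in $O$, and a closed free manifold $N$ with a branched structure, such that $N^\circ$ contains the connected triple covering of the solid torus $V'=S^3\setminus\inte V$, with the structure pulled back from $S^3$.
\end{prop}

\Pf Take $V$ and $L$ from Lemma \ref{lemma:necklace}. We construct $N$ as a covering of $S^3$ of degree five branched along $L$. After changing the coordinates in the interior of $V$ we may assume that $L$ is in the standard position described above.

\medskip
{\em The covering of one clasp.} The disc $\Delta_n=\{u=n/m\}$ meets $L$ at two points, both on $c_n$. The ball $Q_n$ between $\Delta_n$ and $\Delta_{n+1}$ contains one half of $c_n$ and one half of $c_{n+1}$, hooked together. Sliding the four endpoints along $\partial Q_n$ to the faces $v=\pm1$ turns these two arcs into a braid with two crossings. So $(Q_n,L\cap Q_n)$ is homeomorphic to the product of an interval with a disc with two marked points, and $Q_n\cap\{v=0\}$ is a cross section. The group $\pi_1(Q_n\setminus L)$ is free on the Wirtinger meridians $x$ of $c_n$ and $y$ of $c_{n+1}$ in that cross section. Let $\widetilde Q_n\rightarrow Q_n$ be the branched covering with monodromy
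$$
x\mapsto(1\,2\,3),\qquad y\mapsto(3\,4\,5).
$$
Over the cross section it is connected and has Euler characteristic $5-4=1$. Hence $\widetilde Q_n$ is a ball.

The half of $c_n$ passes once under the other arc. Its meridians at its two ends are therefore $x$ and $y^{\pm1}xy^{\mp1}$, and it meets $\Delta_n$ in opposite directions at these ends. The same holds for the half of $c_{n+1}$ and $\Delta_{n+1}$, with $x$ and $y$ exchanged. So on each of the two discs the standard loops around the two marked points have monodromies of the form
\begin{equation}\label{pair}
(a\,b\,c),\qquad (a\,b\,d)^{-1},
\end{equation}
with $a,b,c,d$ distinct. This form is preserved if the two permutations are exchanged or if both are inverted, and all pairs of this form are conjugate in the symmetric group. Consequently $\widetilde Q_{n-1}$ and $\widetilde Q_n$ induce isomorphic branched coverings of $\Delta_n$.

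The product of the permutations (\ref{pair}) is a 3-cycle. Thus the covering of $\Delta_n$ has two components. One has degree four and Euler characteristic zero; it is an annulus $A_n$ whose boundary curves have degrees three and one. The other is a disc $E_n$ of degree one.

\medskip
{\em The covering of the sphere.} The quotient $V_0$ of $V$ by the translation $u\mapsto u+2/m$ is the union of $Q_1$ and $Q_2$ along two discs. Glue $\widetilde Q_1$ and $\widetilde Q_2$ over these discs to obtain a branched covering of $V_0$, and let $\widetilde V\rightarrow V$ be its pull back.

The monodromy of $\mu$ is a 3-cycle. The monodromy of the longitude of $V_0$ commutes with it, so it lies in a group isomorphic to $\Z/3\times\Z/2$. The curve $\lambda$ covers that longitude $m/2$ times and $6$ divides $m/2$, so $\lambda$ has trivial monodromy. The Seifert longitude $\lambda'$ of $V$ differs from $\lambda$ by a multiple of $3\mu$, so it has trivial monodromy too. As $V$ is unknotted, $V'$ is a solid torus with meridian $\lambda'$. The covering therefore extends over $V'$ without branching, by three solid tori of degrees $3$, $1$ and $1$. We obtain a closed connected manifold $N$ and a branched covering $p:N\rightarrow S^3$.

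\medskip
{\em The branched structure.} Write $c_n=g_n\Lambda$ with $g_n\in G$, and take $r$ so close to $1$ that the solid tori $g_nT_r$ are disjoint and contained in $\inte V$. The meridian of $c_n$ acts by a 3-cycle, and its longitude commutes with it. So $p^{-1}(g_nT_r)$ has one component $U_n$ of degree three, and $p$ is a local homeomorphism on the remaining components. Pull back the structure of $S^3$ to $N\setminus\bigcup\inte U_n$. Then $g_n^{-1}p$ makes $\partial U_n$ a triple torus whose fiber is a meridian of $U_n$.

Its twist $\tau_n$ is characterized as follows: on the three sheets of $U_n$, the Seifert longitude of $c_n$ acts as the power $\tau_n$ of the meridian. The pair formed by these two curves is determined, up to a common change of sign, by the curve $c_n$ in the oriented manifold $V$, because $c_n$ lies in a ball of $V$. The translation $u\mapsto u+2/m$ lifts to $\widetilde V$, so $\tau_{n+2}=\tau_n$. Therefore
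$$
\sum_n\tau_n=\frac m2(\tau_1+\tau_2)=0\quad\mbox{in }\Z/3 .
$$

\medskip
{\em The fundamental group.} The manifold $\widetilde V$ is a union of balls glued along the connected surfaces $A_n$ and $E_n$. By van Kampen's theorem, $\pi_1(\widetilde V)$ is the fundamental group of the dual graph. This graph has a vertex for each $\widetilde Q_n$, and edges $a_n$ and $e_n$ for $A_n$ and $E_n$.

Choose $\lambda'$ meeting each $\partial\Delta_n$ once. Each of the three solid tori over $V'$ kills a lift of $\lambda'$. So $\pi_1(N)$ is the fundamental group of the complex obtained by attaching three 2-cells to the graph. The first cell, which comes from the solid torus of degree three, is attached along $a_1a_2\cdots a_m$. Each of the other two runs, for every $n$, once over $a_n$ or once over $e_n$. It runs over $e_n$ exactly when its boundary torus contains $\partial E_n$.

The curves $\partial E_1$ and $\partial E_2$ lie on different tori. Otherwise $E_1$, $E_2$ and the annulus between them would form a component of $\partial\widetilde Q_1$ of degree one, whereas $\partial\widetilde Q_1$ is connected of degree five. We can therefore collapse the last two cells from the free edges $e_1$ and $e_2$. After that we collapse the first cell from $a_1$. The complex is homotopy equivalent to a graph, and $N$ is free.
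\EPf

\section{Construction of branched fillings}\label{section:branched}

An immersed sphere which bounds a structure can always be pushed outwards. The next lemma allows us to push it inwards, one disc at a time. Let $D$ be the closed unit disc, $J$ an open interval and $Q=D\times[0,1]$.

\begin{lem}\label{lemma:box}
Let $F:D\times J\rightarrow S^3$ be an orientation preserving embedding. Let $H:Q\rightarrow J$ be a smooth function with $\partial H/\partial s>0$ at every point of $\partial Q$, and put
$$
\Psi(y,s)=F(y,H(y,s)).
$$
There exists a smooth closed ball $B\subset\inte Q$ such that $\Psi$ is an orientation preserving local diffeomorphism on $Q\setminus\inte B$ and $\Psi|_{\partial B}$ has a branched filling.
\end{lem}

\Pf Choose $0<r_0<1$ such that $\partial H/\partial s>0$ whenever $|y|\geq r_0$. The curve
$$
K_0=\Psi\bigl(\{|y|=r_0\}\times\{1/2\}\bigr)
$$
bounds the embedded disc $\Psi(\{|y|\leq r_0\}\times\{1/2\})$, so it is an unknot. It is contained in the open set $O=S^3\setminus\Psi(\partial Q)$.

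Two distinct points of $\partial Q$ with the same image must be of the form $(y,0)$ and $(y,1)$, with $|y|<r_0$. Choose a radius $I$ of $D$ containing $y$. Join the two points by the path in $\partial Q$ which goes out along $I\times\{0\}$, up the side of $Q$ and back along $I\times\{1\}$. Its image is a loop in the strip $F(I\times J)$. The knot $K_0$ meets this strip transversally at one point. The loop crosses the vertical line through that point twice, once below it going outwards and once above it going inwards. So the loop has linking number $\pm1$ with $K_0$.

Apply Proposition \ref{proposition:covering} to $K_0$ and $O$, and let $\widehat V'\subset N^\circ$ be the triple covering of $V'$. The map $\Psi$ sends a simply connected neighborhood of $\partial Q$ into $\inte V'$, so it lifts there to a map $\widehat\Psi$ with values in $\widehat V'$. The loops considered above lie outside $O$, hence they have linking number $\pm1$ with the core of $V$, and their lifts to $\widehat V'$ are not closed. It follows that $\widehat\Psi$ is injective on $\partial Q$. Being an orientation preserving local diffeomorphism near $\partial Q$, it is an embedding on a neighborhood of $\partial Q$.

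Choose $B$ such that $Q\setminus\inte B$ is contained in that neighborhood. The sphere $\widehat\Psi(\partial B)$ bounds a ball in the solid torus $\widehat V'$. It cuts $N$ into two free manifolds, one containing no tube and the other containing all of them. Both have branched structures, and one of them induces on the sphere the orientation of $\partial B$. That one is the required filling.
\EPf

\begin{prop}\label{proposition:branched}
Every immersion $f:S^2\rightarrow S^3$ has a branched filling.
\end{prop}

\Pf Extend $f$ to an orientation preserving local diffeomorphism $F:S^2\times J\rightarrow S^3$, where $J=(-\delta,\delta)$ and $F(x,0)=f(x)$. Choose closed discs $D_1,\dots,D_n$ whose interiors cover $S^2$ and on which $f$ is injective. For small $\delta$, the map $F$ embeds each $D_i\times J$. For a smooth function $a:S^2\rightarrow J$ put $f_a(x)=F(x,a(x))$.

We claim that if one immersion $f_a$ has a branched filling, then every $f_b$ has one. Let $\chi_i$ be a partition of unity with $\chi_i$ supported in $\inte D_i$. Let $\beta:\R\rightarrow[0,1]$ be smooth, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. On $S^2\times[0,n]$ define
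$$
H(x,s)=a(x)+\eps s+\bigl(b(x)-a(x)-n\eps\bigr)\sum_{i=1}^n\beta(s-i+1)\chi_i(x).
$$
Then $H(x,0)=a(x)$ and $H(x,n)=b(x)$. For small $\eps>0$ the function $H$ takes values in $J$, since for $\eps=0$ it lies between $a$ and $b$. Moreover $\partial H/\partial s=\eps$ outside the interiors of the boxes $D_i\times[i-1,i]$.

Lemma \ref{lemma:box} gives a ball in the interior of each box. Outside these balls the map $F(x,H(x,s))$ defines a spherical structure. Replace each ball by the branched filling of its boundary, and glue a branched filling of $f_a$ along $S^2\times\{0\}$. All the gluings are along spheres, so the resulting manifold is free, and the sum of its twists is zero. It is a branched filling of $f_b$, which proves the claim.

Every immersion which is $C^1$ close to $f$ is the composition of an orientation preserving diffeomorphism of $S^2$ with some $f_a$. So the existence of a branched filling is a locally constant property on the space of immersions. An immersed sphere misses a point of $S^3$, and by Smale's theorem \cite{Sm} any two immersions of $S^2$ in $\R^3$ are regularly homotopic. It is thus enough to consider an embedding onto a round sphere, which is filled by one of the two balls that it bounds.
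\EPf

\section{Removing the branch locus}\label{section:removing}

We first construct a triple torus whose fiber bounds a disc on the side where the structure is defined. This is where we use that the order of branching is odd.

\begin{lem}\label{lemma:solidtorus}
There exist a solid torus $Z$ and a spherical structure on the complement $Z_0$ of an open ball in $\inte Z$, such that $\partial Z$ is a triple torus with twist zero whose fiber is a meridian of $Z$.
\end{lem}

\Pf Let $e:\C\times\R\rightarrow S^3$ be the inverse stereographic projection from $(1,0)$, normalized so that
$$
e(v,0)=\left(\frac{|v|^2-1}{|v|^2+1},\ \frac{2v}{|v|^2+1}\right).
$$
Let $R_\theta(z,w)=(\exp(i\theta)z,w)$. On $Z=\{u\in\C : |u|\leq2\}\times\R/2\pi\Z$ define
$$
f_0(u,\theta)=R_\theta\, e(u^3,0).
$$
On the collar $\{1<|u|\leq2\}$ this is a covering of degree three of $\{0<|z|\leq 63/65\}$. The preimage of $h$ is a meridian of $Z$, and $\sigma$ lifts to a closed curve. So $\partial Z$ is a triple torus with twist zero.

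We modify $f_0$ on the meridian disc $\Delta=\{\theta=0\}$ using the formula for Enneper's surface. Let $\chi$ be a smooth function equal to $1$ for $|u|\leq1/2$ and to $0$ for $|u|\geq1$, and put
$$
\iota(u)=e\bigl(u^3-\eps\chi(u)\bar u,\ \chi(u)\Re u^2\bigr).
$$
For small $\eps>0$ the first argument of $e$ has rank two on $\{1/2\leq|u|\leq 2\}$. For $|u|\leq1/2$, a nonzero vector $X$ in the kernel of its differential satisfies $3u^2X=\eps\bar X$. Then $3(uX)^2=\eps|X|^2>0$, so $uX$ is real and nonzero, and the differential of $\Re u^2$ takes the value $2\Re(uX)\neq0$ on $X$. Thus $\iota$ is an immersion of $\Delta$. It agrees with $f_0$ for $|u|\geq1$.

The transverse vector field $\partial f_0/\partial\theta$, restricted to $\{|u|\geq5/4\}$, extends to a transverse field along $\iota$. Using it, extend $\iota$ to a local diffeomorphism on $\{|\theta|<\eta\}$, for small $\eta$, which agrees with $f_0$ for $|u|\geq3/2$. Together with $f_0$ on $\{|u|>3/2\}$, this gives a local diffeomorphism from a neighborhood of $\partial Z\cup\Delta$ to $S^3$. Let $Z_0$ be a small regular neighborhood of $\partial Z\cup\Delta$, with the orientation and the structure pulled back from $S^3$. Its complement in $Z$ is an open ball.
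\EPf

\begin{thm}\label{theorem:filling}
Every immersion $f:S^2\rightarrow S^3$ has a filling.
\end{thm}

\Pf By Proposition \ref{proposition:branched}, $f$ has a branched filling $W_1$. We may assume that it has at least one tube. Apply the same proposition to the developing map of the boundary sphere of $Z_0$, with the orientation opposite to the one induced by $Z_0$. We obtain a branched filling $W_2$ which can be glued to $Z_0$. Let $U_1,\dots,U_m$ be all the tubes of $W_1$ and $W_2$. The manifold
$$
Y=W_1^\circ\ \sqcup\ (Z_0\cup W_2^\circ)
$$
has a spherical structure. Its boundary consists of $S^2$ and the triple tori $\Theta_0=\partial Z$ and $\Theta_i=\partial U_i$, $1\leq i\leq m$. Let $r_i$ be their radii and $\tau_i$ their twists. We have $\tau_0+\dots+\tau_m=0$.

\medskip
{\em The circle bundle.} The regular hyperbolic $4g$-gon with angles $\pi/(2g)$ is a fundamental domain for a closed surface $\Sigma$ of genus $g$, and its inradius tends to infinity with $g$. Choose $g\equiv1\pmod 3$ so large that $\Sigma$ contains disjoint embedded closed discs $D_0,\dots,D_m$, with $D_i$ isometric to $\{|z|\leq r_i\}$. Put $\Sigma_0=\Sigma\setminus\bigcup\inte D_i$, and let $C_0$ be the restriction to $\Sigma_0$ of the bundle $C_\Sigma$ of \ref{subsection:bundles}.

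The part of $C_\Sigma$ over a neighborhood of $D_i$ is isomorphic, as a principal bundle with a spherical structure, to $\{|z|<r_i+\eta\}\subset S^3$. In this way the corresponding boundary torus of $C_0$ is identified with $\partial T_{r_i}$, and $C_0$ lies on the side $|z|\geq r_i$. Let $\sigma_i$ be the curve $\sigma$ on that torus. It bounds a section over $D_i$. So $H_1(C_0)$ is generated by $h,\sigma_0,\dots,\sigma_m$ and $2g$ further classes, with the single relation
$$
\sigma_0+\dots+\sigma_m=\pm\, e(C_\Sigma)\,h,
$$
where $e(C_\Sigma)$ is the Euler number. This number is divisible by three. Hence there is a homomorphism $H_1(C_0)\rightarrow\Z/3$ with $h\mapsto1$ and $\sigma_i\mapsto\tau_i$ for every $i$.

Let $P\rightarrow C_0$ be the associated triple covering, with the pulled back structure. It is an oriented circle bundle over $\Sigma_0$, so $P\cong\Sigma_0\times S^1$. Its boundary torus over $\partial D_i$ is isomorphic to $\Theta_i$ as a covering of $\partial T_{r_i}$. Glue $P$ to $Y$ by these isomorphisms. Near $\Theta_i$ the manifold $Y$ covers the side $|z|\leq r_i$ and $P$ covers the side $|z|\geq r_i$. Therefore
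$$
W=Y\cup P
$$
has a spherical structure. It is compact and connected, its boundary is $S^2$, and its developing map along the boundary is $f$.

\medskip
{\em The topology of $W$.} We have to show that $W$ is free. The fiber of $P$ is glued to the meridian of $Z$ and to the meridian of each $U_i$. Choose $2g+m-1$ disjoint arcs in $\Sigma_0$, with endpoints on $\partial D_0$, which cut $\Sigma_0$ into $m$ annuli, each containing one of $\partial D_1,\dots,\partial D_m$. Over each arc there is an annulus of $P$, which two meridian discs of $Z$ complete to a sphere in $P\cup Z$.

Cut $P\cup Z$ along these disjoint spheres and cap with balls. Each resulting piece is the product of an annulus with $S^1$, with one boundary torus filled so as to kill the fiber. So we obtain $m$ solid tori, with boundaries $\Theta_1,\dots,\Theta_m$ and with the fibers as meridians.

After an isotopy supported in $\inte Z$, the spheres avoid the closure of the ball $Z\setminus Z_0$, and so they lie in $W$. Cut $W$ along them and along $\partial W_2$, and cap all the new boundary spheres. The part $P\cup Z_0$ becomes the $m$ solid tori just described, and these restore the tubes $U_i$. The result is the disjoint union of $W_1$ and of $W_2$ capped with a ball. Both are free, so $W$ is free.
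\EPf

\section{The stable h-principle}\label{section:hprinciple}

Let $M$ be a connected oriented three manifold and $\rho:\pi_1(M)\rightarrow G$ a representation. Let $X_\rho\rightarrow M$ be the associated flat bundle with fiber $S^3$, and $T^v$ its vertical tangent bundle. A smooth section $s$ has a covariant derivative $\nabla s:TM\rightarrow s^*T^v$. A spherical structure with holonomy $\rho$ is given by a section for which $\nabla s$ is an orientation preserving isomorphism.

\begin{dfn}
A formal structure with holonomy $\rho$ is a pair $(s,\Phi)$, where $s$ is a continuous section of $X_\rho$ and $\Phi:TM\rightarrow s^*T^v$ is an orientation preserving isomorphism. It is genuine on an open set if $s$ is smooth and $\Phi=\nabla s$ there.
\end{dfn}

We form $M_k$ by placing all the summands inside a closed ball $B\subset M$, so that $M\setminus\inte B$ is a subset of $M_k$.

\begin{thm}\label{theorem:hprinciple}
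Let $M$ be a closed connected oriented three manifold. Let $A\subset M$ be a compact submanifold of dimension three, possibly empty, with connected complement, and let $B\subset M\setminus A$ be a closed ball. Let $(s,\Phi)$ be a formal structure with holonomy $\rho$ which is genuine near $A$. Then, for all sufficiently large $k$, the manifold $M_k$ has a spherical structure whose restriction to $M\setminus\inte B$ has holonomy $\rho$ and is homotopic to $(s,\Phi)$ through formal structures, relative to $A$.
\end{thm}

\Pf We use the Smale--Hirsch theorem in the following form (see \cite{Hi} and \cite[Chapter 7]{EM2}). Let $j\leq2$. A map $D^j\times D^{3-j}\rightarrow S^3$ covered by a fiberwise isomorphism of the tangent bundles, equal to the differential of the map near $\partial D^j\times D^{3-j}$, is homotopic through such pairs to an immersion with its differential. The homotopy is constant near $\partial D^j\times D^{3-j}$.

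As $M\setminus A$ is connected, $M\setminus\inte B$ is obtained from $A$ by attaching handles of index at most two. The flat bundle is trivial over each handle. We apply the theorem to the handles in turn, extending each homotopy to the rest of the manifold. This deforms $(s,\Phi)$, relative to $A$, to a genuine structure on $M\setminus\inte B$.

Its developing map along $\partial B$ is an immersion of a sphere. Replace $B$ by a filling of this immersion, which exists by Theorem \ref{theorem:filling}. As the filling is free, we obtain a structure on $M_{k_0}$ for some $k_0$. Further summands $S^2\times S^1$ are added inside the filling, as in section \ref{section:definition}.
\EPf

\begin{thm}\label{theorem:existence}
Let $M$ be a closed connected oriented three manifold. For all sufficiently large $k$, the manifold $M\#\,k(S^2\times S^1)$ admits a spherical CR structure inducing its orientation. It also admits a flat conformal structure.
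\end{thm}

\Pf The manifold $M$ is parallelizable. Apply Theorem \ref{theorem:hprinciple} with $A$ empty, $\rho$ trivial, $s$ constant and $\Phi$ an oriented trivialization of $TM$.
\EPf

The summands cannot be omitted in general, as Goldman's examples \cite{G1} show.

\subsection{Holonomy}\label{subsection:holonomy}

Let $G=\PU(2,1)$ and let $M$ be closed. The structure group of $X_\rho$ reduces to the maximal compact subgroup $\Un(2)$, so $X_\rho$ is the unit sphere bundle of a Hermitian bundle of rank two. We denote its first Chern class by $c_1(\rho)\in H^2(M,\Z)$.

Along a section $s$, the contact planes of the fibers form the complex line bundle $s^\perp$, whose Chern class is $c_1(\rho)$. So a formal structure determines an oriented plane field $\Phi^{-1}(s^\perp)$ with Euler class $c_1(\rho)$. For a genuine structure this is its contact structure.

Conversely, every oriented plane field $\xi$ with Euler class $e(\xi)=c_1(\rho)$ comes from a formal structure with holonomy $\rho$. Indeed, a section $s$ exists because $S^3$ is 2-connected. The oriented plane bundles $\xi$ and $s^\perp$ are isomorphic, and an isomorphism extends to an orientation preserving one from $TM\cong\xi\oplus\R$ to $s^*T^v\cong s^\perp\oplus\R$.

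\begin{thm}\label{theorem:holonomy}
Let $M$ be a closed connected oriented three manifold. A representation $\rho:\pi_1(M)\rightarrow\PU(2,1)$ is the restriction of the holonomy of a spherical CR structure on some $M_k$ if and only if $c_1(\rho)\in2H^2(M,\Z)$.
\end{thm}

\Pf Restriction identifies $H^2(M,\Z)$ with $H^2(M\setminus\inte B,\Z)$. On both manifolds the Euler classes of oriented plane fields are exactly the elements of $2H^2(M,\Z)$, as one sees by trivializing $TM$ and viewing plane fields as maps to $S^2$. This proves necessity. Sufficiency follows from the discussion above and Theorem \ref{theorem:hprinciple}.
\EPf

\subsection{Manifolds with boundary}

The next result holds in the CR case and in the conformal case.

\begin{thm}\label{theorem:embedding}
Every compact connected three manifold $A$ with boundary, equipped with a spherical structure, is isomorphic to a submanifold of a closed manifold with a spherical structure.
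\end{thm}

\Pf Extend the structure to the manifold $A^+$ obtained by adding a thin collar to $A$. Let $s$ be its section. Let $M$ be the double of $A^+$ and $q:M\rightarrow A^+$ the folding map. We pull back the flat bundle and the section by $q$.

On the first half of $M$ the map $dq$ is the identity. On the second half $dq$ reverses orientation, so $-dq$ preserves it. Along the common boundary, $-dq$ is the rotation of angle $\pi$ about the normal direction. This is homotopic to the identity through rotations, because the boundary is oriented. Interpolating in a collar, we obtain an orientation preserving isomorphism $TM\rightarrow q^*TA^+$ which is the identity on the first half. Its composition with $\nabla s$ defines a formal structure on $M$ which is genuine near $A$. Now apply Theorem \ref{theorem:hprinciple}.
\EPf

\section{Overtwisted spherical CR structures}

In this section $G=\PU(2,1)$. Recall that a contact structure is overtwisted if there is an embedded disc tangent to it along its boundary, and tight otherwise. Let $\Pi$ be the Poincar\'e homology sphere and $\overline\Pi$ the same manifold with the opposite orientation.

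\begin{thm}\label{theorem:overtwisted}
For all sufficiently large $k$:
\begin{itemize}
\item The manifold $\Pi\#\overline\Pi\#\,k(S^2\times S^1)$ has a spherical CR structure and has no tight contact structure.
\item The connected sum of $k$ copies of $S^2\times S^1$ has an overtwisted spherical CR structure.
\end{itemize}
\end{thm}

\Pf Etnyre and Honda \cite{EH} proved that the Poincar\'e sphere, with one of its two orientations, has no positive tight contact structure. A tight contact structure on a connected sum induces tight contact structures of the same sign on the summands (\cite{Co}, see also \cite{DG}). So the first manifold has no tight contact structure of either sign. It has a spherical CR structure by Theorem \ref{theorem:existence}.

In one of these manifolds choose a closed ball containing an overtwisted disc in its interior. Give its boundary the opposite orientation and fill it by Theorem \ref{theorem:filling}. The union of the ball and the filling is a closed free manifold with an overtwisted spherical CR structure. Further summands can be added away from the disc.
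\EPf

We call a contact structure spherical if it underlies a spherical CR structure. In the last statement contact structures are positive and oriented.

\begin{thm}\label{theorem:contact}
Let $(M,\xi)$ be a closed connected contact three manifold. The following conditions are equivalent:\newline
1. For some $k$ there is a contact structure $\eta$ on the connected sum of $k$ copies of $S^2\times S^1$ such that the contact connected sum $\xi\#\eta$ on $M_k$ is spherical.\newline
2. There is a representation $\rho:\pi_1(M)\rightarrow\PU(2,1)$ with $c_1(\rho)=e(\xi)$.\newline
They hold whenever $e(\xi)$ is a torsion class, and in particular for every contact structure on a rational homology sphere.
\end{thm}

\Pf The first condition implies the second by restriction to $M\setminus\inte B$ and \ref{subsection:holonomy}.

Assume the second condition, and let $B$ be a standard Darboux ball for $\xi$. By \ref{subsection:holonomy} and Theorem \ref{theorem:hprinciple}, some $M_k$ has a spherical contact structure $\xi'$ which is homotopic to $\xi$, as a plane field, on $M\setminus\inte B$. Take the connected sum, away from $M\setminus\inte B$, with the second example of Theorem \ref{theorem:overtwisted}. After increasing $k$ we may thus assume that $\xi'$ is overtwisted.

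Extending the homotopy, we see that $\xi'$ is homotopic on $M_k$ to a plane field equal to $\xi$ near $M\setminus\inte B$. Such a field has the form $\xi\#\eta_0$, where $\eta_0$ is a plane field on the sum of the copies of $S^2\times S^1$ which is a standard contact structure near the ball used for the connected sum.

We now use Eliashberg's theorem \cite{E}. It states that a plane field on a closed connected three manifold which is contact near a ball is homotopic, relative to that ball, to a contact structure which is overtwisted in its complement. It also states that two overtwisted structures which are homotopic as plane fields are isotopic. By the first part we replace $\eta_0$ by a contact structure $\eta$ for which $\xi\#\eta$ is overtwisted. By the second part $\xi\#\eta$ is isotopic to $\xi'$, so it is spherical.

Finally, every torsion class in $H^2(M,\Z)$ is the Chern class of a flat Hermitian line bundle. It is therefore equal to $c_1(\rho)$ for a representation with values in $\Un(1)\times\{1\}\subset\Un(2)$.
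\EPf

\begin{thebibliography}{ZZ99}

\bibitem[A]{A} Acosta, M. : Spherical CR uniformization of Dehn surgeries of the Whitehead link complement. Geom. Topol. 23 (2019), 2593-2664.

\bibitem[BC]{BC} Bestvina, M. , Cooper, D. : A wild Cantor set as the limit set of a conformal group action on $S^3$. Proc. Amer. Math. Soc. 99 (1987), 623-626.

\bibitem[BS]{BS} Burns, D. , Shnider, S. : Spherical hypersurfaces in complex manifolds. Invent. Math. 33 (1976), 223-246.

\bibitem[C]{C} Cartan, E. : Sur la g\'eom\'etrie pseudo-conforme des hypersurfaces de l'espace de deux variables complexes, I. Ann. Mat. Pura Appl. (4) 11 (1932), 17-90.

\bibitem[Cas]{Cas} Casella, A. : Branched Cauchy-Riemann structures on once-punctured torus bundles. arXiv:1902.03662.

\bibitem[Ch]{Ch} Cheng, J.-H. : Contact topology and CR geometry in three dimensions. arXiv:math/0106071.

\bibitem[Co]{Co} Colin, V. : Chirurgies d'indice un et isotopies de sph\`eres dans les vari\'et\'es de contact tendues. C. R. Acad. Sci. Paris S\'er. I Math. 324 (1997), 659-663.

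\bibitem[DF]{DF} Deraux, M. , Falbel, E. : Complex hyperbolic geometry of the figure-eight knot. Geom. Topol. 19 (2015), 237-293.

\bibitem[DG]{DG} Ding, F. , Geiges, H. : A unique decomposition theorem for tight contact 3-manifolds. Enseign. Math. (2) 53 (2007), 333-345.

\bibitem[E]{E} Eliashberg, Y. : Classification of overtwisted contact structures on 3-manifolds. Invent. Math. 98 (1989), 623-637.

\bibitem[EM1]{EM1} Eliashberg, Y. , Mishachev, N. : Wrinkling of smooth mappings and its applications, I. Invent. Math. 130 (1997), 345-369.

\bibitem[EM2]{EM2} Eliashberg, Y. , Mishachev, N. : Introduction to the h-principle. Graduate Studies in Mathematics, 48. American Mathematical Society, 2002.

\bibitem[EH]{EH} Etnyre, J. , Honda, K. : On the nonexistence of tight contact structures. Ann. of Math. (2) 153 (2001), 749-766.

\bibitem[FG]{FG} Falbel, E. , Gusevskii, N. : Spherical CR-manifolds of dimension 3. Bol. Soc. Brasil. Mat. 25 (1994), 31-56.

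\bibitem[FV]{FV} Falbel, E. , Veloso, J. M. : Flag structures on real 3-manifolds. arXiv:1804.11096.

\bibitem[FW]{FW} Falbel, E. , Wang, J. : Branched spherical CR structures on the complement of the figure eight knot. arXiv:1304.0112.

\bibitem[FS]{FS} Freedman, M. , Skora, R. : Strange actions of groups on spheres. J. Differential Geom. 25 (1987), 75-98.

\bibitem[GKM]{GKM} Gallo, D. , Kapovich, M. , Marden, A. : The monodromy groups of Schwarzian equations on closed Riemann surfaces. Ann. of Math. (2) 151 (2000), 625-704.

\bibitem[Ge]{Ge} Geiges, H. : An introduction to contact topology. Cambridge University Press, 2008.

\bibitem[G1]{G1} Goldman, W. M. : Conformally flat manifolds with nilpotent holonomy and the uniformization problem for 3-manifolds. Trans. Amer. Math. Soc. 278 (1983), 573-583.

\bibitem[G2]{G2} Goldman, W. M. : Complex hyperbolic geometry. Oxford University Press, 1999.

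\bibitem[He]{He} Hempel, J. : 3-manifolds. Ann. of Math. Stud., 86. Princeton University Press, 1976.

\bibitem[Hi]{Hi} Hirsch, M. : Immersions of manifolds. Trans. Amer. Math. Soc. 93 (1959), 242-276.

\bibitem[Hw]{Hw} Hwang, S. : Moebius structures on 3-manifolds. Ph.D. thesis, University of Utah, 2001.

\bibitem[J]{J} Jacobowitz, H. : Locally CR spherical three manifolds. arXiv:1303.5286.

\bibitem[K]{K} Kapovich, M. : Conformally flat metrics on 4-manifolds. J. Differential Geom. 66 (2004), 289-301.

\bibitem[L]{L} Luo, F. : M\"obius cone structures on 3-manifolds. J. Differential Geom. 41 (1995), 319-341.

\bibitem[MX]{MX} Ma, J. , Xie, B. : Spherical CR uniformizations of a sequence of hyperbolic 3-manifolds. arXiv:2608.11571.

\bibitem[MT]{MT} Morgan, J. , Tian, G. : Ricci flow and the Poincar\'e conjecture. Clay Mathematics Monographs, 3. American Mathematical Society, 2007.

\bibitem[S]{S} Schwartz, R. E. : Spherical CR geometry and Dehn surgery. Ann. of Math. Stud., 165. Princeton University Press, 2007.

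\bibitem[Sm]{Sm} Smale, S. : A classification of immersions of the two-sphere. Trans. Amer. Math. Soc. 90 (1959), 281-290.

\end{thebibliography}
\end{document}
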